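# EFFECTIVE DIVISORS ON $\overline{M}_{0,n}$, RANDOM ORDERINGS, AND THE F-CONJECTURE

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the pseudoeffective cone of $\overline{M}_{0,n}$, for all $n$ and in every characteristic, up to a factor that is a fixed power of $\log n$. It lies in an explicit rational polyhedral cone, defined by removing the marked points one at a time in random order, and every class in that cone becomes pseudoeffective when its Kapranov degree is multiplied by this factor. The cone of boundary divisors, by contrast, can be off by a factor of order $\sqrt n$. The polyhedral cone contains all F-nef divisors. Hence the F-conjecture, which Alexeev has disproved, holds for moving curves up to the same polylogarithmic factor. The effective divisors we need come from a correlation inequality for Hilbert series.

## 1. Introduction

This paper concerns the degree that an invariant of $n$ points on the line must have in order to vanish to prescribed orders where the points collide. We work over an algebraically closed field $\Bbbk$ of any characteristic, and $C$ denotes an absolute constant that may change from line to line.

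### 1.1. Effective divisors.

Let $n\geq5$, $N=n-1$ and $V=\{1,\dots,N\}$. Kapranov [Kap93] presents $\overline{M}_{0,n}$ as an iterated blow-up of $\mathbb P(\Bbbk^V/\Bbbk)$ along the diagonals. Every real divisor class is then uniquely of the form
$$dH-\sum_{I\subset V,\ 3\le |I|\le N-1}m_IE_I ,$$
where $H=\psi_n$ and $E_I$ is the boundary divisor on which the points of $I$ collide. This class is pseudoeffective exactly when $d\geq\alpha(m)$, for a certain threshold $\alpha(m)$. To know the cone $\overline{\mathrm{Eff}}(\overline M_{0,n})$ is to know the function $\alpha$.

Fulton asked whether the boundary divisors generate this cone. They do for symmetric classes [KM13], but Keel and Vermeire found another extremal ray for $n=6$ [Ver02], and the cone was computed in that case in [HT02]. Further extremal rays were constructed in [CT13, Opi16, DGJ17]. The cone is not polyhedral for $n\geq10$ [CLTU23]; see [Mul25, Bra26] for related results with smaller $n$. We know of no earlier description of it, exact or approximate, that is meaningful for large $n$.

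Bolognesi and Giansiracusa [BG15] identify line bundles on $\overline M_{0,n}$ by restricting invariants of point configurations to the boundary and using induction. We apply the same principle to a single section, restricting it along a random chain of boundary divisors. This leads to the following linear program.

**Definition 1.1.** An *online cover* of $m$ assigns to each ordering $(j_1,\dots,j_N)$ of $V$ weights $k_j\geq0$, $j\in V$, such that

(i) $k_{j_s}$ depends only on $(j_1,\dots,j_s)$;

(ii) $\sum_{j\in I}k_j\geq m_I$ for every $I$.

Let $\beta(m)$ be the least $B$ for which some online cover satisfies, on average over all orderings,
$$\mathbb E\,[\,k_{j_{N-s+1}}+\dots+k_{j_N}]\ \le\ \frac{s(s-1)}{N(N-1)}\,B\qquad(1\le s\le N).$$

The classes with $d\geq\beta(m)$ form a rational polyhedral cone $\mathcal P_n$ that does not depend on $\Bbbk$. Our main result compares it with the effective cone.

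**Theorem 1.2.** *There is an absolute constant $C$ such that, with $\Lambda_n=C(\log n)^{30}$,*
$$\beta(m)\ \le\ \alpha(m)\ \le\ \Lambda_n\,\beta(m)$$
*for all $n$, $\Bbbk$ and $m$. That is, $\overline{\mathrm{Eff}}(\overline M_{0,n})\subseteq\mathcal P_n$, and if $dH-\sum m_IE_I$ lies in $\mathcal P_n$ then $\Lambda_ndH-\sum m_IE_I$ is pseudoeffective.*

In particular, the effective cones in any two characteristics agree up to the factor $\Lambda_n$.

### 1.2. The F-conjecture.

A divisor is *F-nef* if it is nonnegative on the one-dimensional boundary strata, the *F-curves*. The F-conjecture [GKM02] predicted that F-nef divisors are nef, or dually that every curve class is a nonnegative combination of F-curves. It is true for $n\le8$ [KM13, FM25]. Pixton showed that an F-nef divisor need not be an effective sum of boundary divisors [Pix13], and Alexeev has now disproved the conjecture in every characteristic [Ale26a, Ale26b]. An approximate birational form of it survives.

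**Theorem 1.3.** *Every F-nef divisor $dH-\sum m_IE_I$ lies in $\mathcal P_n$, so $\Lambda_ndH-\sum m_IE_I$ is pseudoeffective. Dually, let $c$ be a movable curve class, and let $h$ be the class of a general line in Kapranov's model. Then $c+(\Lambda_n-1)(H\cdot c)\,h$ is a nonnegative combination of F-curves.*

### 1.3. Constructing invariants.

Write $\operatorname{ord}_IP$ for the order of a polynomial $P\in\Bbbk[x_1,\dots,x_N]$ along the diagonal on which the $x_i$, $i\in I$, coincide. For positive numbers $p_j$ put
$$p^S=\prod_{j\in S}p_j,\qquad p^{[U]}=\max\{p^S: S\subset U,\ |S|=|U|-2\}.$$
Thus $p^{[U]}$ is the product over $U$ with the two smallest factors left out. The upper bound in Theorem 1.2 uses only the boundary divisors and those supplied by the next result.

**Theorem 1.4.** *Let $p_j\le 1/8$, $j\in V$, be powers of $2$ taking $\ell$ distinct values. Let $\mathcal U$ be any family of subsets of $V$ with at least two elements each. There is a nonzero polynomial $P$ with $\operatorname{ord}_UP\geq|U|-1$ for all $U\in\mathcal U$ and*
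$$\deg P\ \le\ 2\ell\sum_{j}\frac1{p_j}+16\sum_{U\in\mathcal U}(4p)^{[U]}.$$

For example, let $V$ be a projective plane of order $q$, and let $m$ be the indicator function of its $N$ lines. Taking all $p_j=1/8$ gives $\alpha(m)\le32N/q$. An effective sum of boundary divisors with these multiplicities has $d\geq N$, since each $x_i-x_j$ vanishes on the diagonal of only one line. So the boundary cone misses $\overline{\mathrm{Eff}}$ by a factor of order at least $\sqrt n$.

The threshold can also be evaluated on regular configurations.

**Corollary 1.5.** *Let $\mathcal I$ be a family of $b$-element subsets of $V$, with $b\geq3$. Suppose that every point lies in exactly $\Delta\geq1$ members, and that every set $U$ with $2\le|U|\le b$ lies in at most $\Delta^{(b-|U|)/(b-1)}$ members. Then*
$$\frac1{\Lambda_n}\cdot\frac Nb\,\Delta^{1/(b-1)}\ \le\ \alpha(\mathbf 1_{\mathcal I})\ \le\ C\cdot\frac Nb\,\Delta^{1/(b-1)} .$$

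A Steiner triple system, for instance, has threshold $N^{3/2+o(1)}$.

The proof of Theorem 1.2 is organized as follows. The lower bound comes from taking leading coefficients (§2). Theorem 1.4 is proved in §3. In §4 we use it to show that the collisions along a moving curve are well spread among the subsets of $V$. In §5 and §6 we show that a well spread set can be placed late in a random ordering so inconspicuously that an online cover cannot pay for it cheaply.

The probabilistic tools are adapted from work on sunflowers and thresholds [ALWZ21, FKNP21, MNSZ22, KZ24] and on global hypercontractivity [KLLM24, KLM23]. We prove the versions that we use.

**Remark 1.6.** The factor $\Lambda_n$ cannot be replaced by $1$, because $\mathcal P_n$ is polyhedral. We have not optimized the exponent, and the theorem is of interest for large $n$. We do not know whether a constant factor suffices, or whether every F-nef divisor is itself effective.

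## 2. Invariants and online covers

In this section we prove that $\mathcal P_n$ contains the effective divisors and the F-nef divisors.

### 2.1. Preliminaries.

Let $R=\Bbbk[x_1,\dots,x_N]$ and $\mathfrak p_I=(x_i-x_j:i,j\in I)$. For $|I|\geq2$, $\operatorname{ord}_IP$ is the largest $a$ with $P\in\mathfrak p_I^a$. We set $\operatorname{ord}_I=0$ for $|I|\le1$. The order increases with $I$.

From now on $m$ may be any real function on the subsets of $V$ with at least two elements. Define
$$\alpha(m)=\inf\{c\deg P:\ c\geq0,\ P\neq0,\ c\operatorname{ord}_IP\geq m_I\text{ for all }I\}.$$
Here $P$ may be taken homogeneous and translation invariant. Indeed, in the coordinates $x_N$ and $x_i-x_N$, every $\mathfrak p_I^a$ is bigraded and has generators not involving $x_N$.

The sections of an integral class $dH-\sum m_IE_I$ are the translation invariant forms of degree $d$ with $\operatorname{ord}_I\geq m_I$. So this $\alpha$ is the threshold of §1.1, where the remaining $m_I$ are zero. The function $\alpha$ is monotone and sublinear. The polynomial $\prod_{i<j}(x_i-x_j)$ shows that $\alpha(\mathbf 1)\le N^2$.

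**Definition 2.1.** A measure $\gamma=(\gamma_I)_{I\subseteq V}$ on the subsets of $V$ is *moving* if $\sum_I\gamma_I\operatorname{ord}_IP\le\deg P$ for all nonzero $P\in R$.

We use three properties.

(M1) If $\gamma$ is moving, then $\gamma\{I:i,j\in I\}\le1$ for $i\neq j$. To see this, take $P=x_i-x_j$.

(M2) A moving measure stays moving if it is decreased, or if it is pushed forward by a map sending each $I$ to a subset of $I$.

(M3) For every $m$ there is a moving $\gamma$ with $\sum\gamma_Im_I=\alpha(m)$.

For (M3), take a linear functional $\gamma\le\alpha$ that agrees with $\alpha$ at $m$. It is nonnegative because $\alpha$ is monotone, and it is moving because $\alpha(\operatorname{ord}P)\le\deg P$.

### 2.2. Leading coefficients.

**Proposition 2.2.** *We have $\beta(m)\le\alpha(m)$.*

*Proof.* A nonzero translation invariant form $P$ of degree $d$ satisfies
$$\sum_j\deg_{x_j}P\geq2d.\tag{1}$$
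Indeed, $P$ has multiplicity $d$ at $(1,\dots,1)$. So does $P(x_1^{-1},x_2^{-1},\dots)\prod_j x_j^{\deg_{x_j}P}$, which is a form of degree $\sum_j\deg_{x_j}P-d$.

Given an ordering of $V$, let $k_{j_1}$ be the degree of $P$ in $x_{j_1}$. Replace $P$ by its leading coefficient in that variable, which is again a translation invariant form, and continue with $j_2$, and so on. The monomial $\prod x_j^{k_j}$ occurs in $P$. Since $\mathfrak p_I\subset(x_i:i\in I)$, we get $\sum_{j\in I}k_j\geq\operatorname{ord}_IP$. Thus $k$ is an online cover of $\operatorname{ord}P$.

The weight of the last $s$ points is the degree of the form that is left when $s$ variables remain. By (1), removing a random one of them multiplies this degree by at most $1-2/s$ on average. Finally,
$$\prod_{u=s+1}^N\Big(1-\frac2u\Big)=\frac{s(s-1)}{N(N-1)}.$$
Hence $\beta(\operatorname{ord}P)\le\deg P$. □

### 2.3. F-nef divisors.

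**Proposition 2.3.** *If $dH-\sum m_IE_I$ is F-nef, then $\beta(m)\le d$.*

*Proof.* Extend $m$ to a function $g$ on all subsets by $g(V)=d$ and $g(I)=0$ for $|I|\le2$. An F-curve is given by three disjoint nonempty sets $X,Y,Z\subset V$, its fourth part containing $n$. By the standard intersection numbers [KM13], the degree of our divisor on it is
$$g(X\cup Y\cup Z)-g(X\cup Y)-g(X\cup Z)-g(Y\cup Z)+g(X)+g(Y)+g(Z).$$
For $j\notin Y$ put $g_j(Y)=g(Y\cup j)-g(Y)$. Taking $X=\{j\}$ shows that $g_j$ is superadditive on disjoint sets. It vanishes on sets with at most one element, so it is nonnegative and monotone.

Give $j_s$ the weight $g_{j_s}(\{j_{s+1},\dots,j_N\})$. Monotonicity and telescoping give $\sum_{j\in I}k_j\geq g(I)$, with equality when $I$ is a final segment. For every set $W$,
$$\sum_{j\in W}g_j(W\setminus j)\ \geq\ \sum_{j\in W}\big(g_j(W\cap[1,j))+g_j(W\cap(j,N])\big)=2g(W).$$
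This replaces (1), and we conclude as in Proposition 2.2. □

Theorem 1.3 follows from this proposition and Theorem 1.2. Its second assertion uses that the F-curves span the cone dual to the F-nef cone.

## 3. A correlation inequality

The goal of this section is Theorem 1.4.

### 3.1. Densities of ideals.

Give $x_j$ a positive integer weight $e_j$, and fix $0<t<1$. For an ideal $J\subset R$, let $J_{\le a}$ be its subspace of elements of weighted degree at most $a$. Set
$$\delta(J)=\frac{\sum_a t^a\dim J_{\le a}}{\sum_at^a\dim R_{\le a}} .$$
Choose a monomial order refining the weighted degree. Let $x^k$ be a random monomial, drawn with probability proportional to $t^{\sum e_jk_j}$. Then $\delta(J)$ is the probability that $x^k$ lies in the initial ideal of $J$.

**Lemma 3.1.** *For any two ideals, $\delta(J\cap J')\geq\delta(J)\,\delta(J')$.*

For monomial ideals this is Harris's inequality [Har60]. The idea of treating relative dimensions as probabilities is that of the quantum local lemma [AKS12].

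*Proof.* Homogenize with a variable $x_0$ of weight $1$, obtaining homogeneous ideals $\tilde J,\tilde J'$ of $\tilde R=R[x_0]$. For a graded module $M$, let $H_M$ be its Hilbert series evaluated at $t$, and put $h(M)=H_M/H_{\tilde R}$. Then $h(\tilde R/\tilde J)=1-\delta(J)$.

If $y$ is homogeneous of degree $e$, then $yM$ is a quotient of $M(-e)$, so $H_{M/yM}\geq(1-t^e)H_M$. The ring $\tilde R/(\tilde J+\tilde J')$ is the quotient of $\tilde R/\tilde J\otimes_\Bbbk\tilde R/\tilde J'$ by the elements $x_j\otimes1-1\otimes x_j$, $0\le j\le N$. Therefore
$$h(\tilde R/(\tilde J+\tilde J'))\geq h(\tilde R/\tilde J)\,h(\tilde R/\tilde J').$$
The ideal $\tilde J\cap\tilde J'$ is the homogenization of $J\cap J'$, and
$$h(\tilde R/(\tilde J\cap\tilde J'))=h(\tilde R/\tilde J)+h(\tilde R/\tilde J')-h(\tilde R/(\tilde J+\tilde J')).$$
The lemma follows. □

### 3.2. Proof of Theorem 1.4.

Sort the sets $U$ according to the second smallest of the numbers $p_j$, $j\in U$, counted with multiplicity. We construct one polynomial for each of the at most $\ell$ classes and multiply them. So assume that this number equals $\theta$ for every $U$.

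Take $e_j=\max(p_j,\theta)/\theta$ and $t=e^{-\theta}$. Given $U$, choose $a\in U$ with $p_a$ smallest, and let $b=|U|-1$. Since $e_a=1$, the substitution $x_j\mapsto x_j+x_a$ for $j\in U\setminus a$ preserves the filtration by weighted degree. It carries $\mathfrak p_U^b$ to $(x_j:j\in U\setminus a)^b$.

There are at most $4^b$ monomials of degree less than $b$ in $b$ variables. Each has probability at most $\prod_{j\in U\setminus a}(1-e^{-p_j})$. Hence
$$\pi_U:=1-\delta(\mathfrak p_U^b)\le(4p)^{U\setminus a}=4\theta\,(4p)^{[U]},\qquad \pi_U\le\tfrac12 .$$
By Lemma 3.1, the ideal $J=\bigcap_U\mathfrak p_U^{|U|-1}$ has $\delta(J)\geq\exp(-2\sum\pi_U)$.

On the other hand, by the concavity of $1-e^{-x}$, the ordinary degree $|k|$ of our random monomial satisfies
$$\mathbb E\,e^{\theta|k|/2}=\prod_j\frac{1-e^{-\theta e_j}}{1-e^{-\theta(e_j-1/2)}}\le\prod_j\frac{e_j}{e_j-1/2}\le\exp\Big(\sum_j\frac\theta{p_j}\Big).$$
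So the initial ideal of $J$ contains a monomial with $\theta|k|/2\le\theta\sum1/p_j+2\sum\pi_U$. Since $J$ is homogeneous for the ordinary grading, it contains a nonzero form of degree
$$|k|\le2\sum_j1/p_j+16\sum_U(4p)^{[U]}.\qquad\square$$

## 4. Moving curves

Theorem 1.4 prevents a moving measure from concentrating on the sets that contain a fixed subset. We now make this precise. Put $\lambda=\log_2N$. A random set $A$ is called *$p$-spread* if $\mathbb P(S\subseteq A)\le p^S$ for all $S$.

### 4.1. Removing a core.

The first lemma is the greedy spread decomposition, as in [KZ24].

**Lemma 4.1.** *Let $\mu$ be a measure of mass $g>0$ on a finite set, each element of which carries a set $Q$. Suppose that $\mu\{S\subseteq Q\}\le Mp^S$ for all $S$. Then the support of $\mu$ can be partitioned into pieces, each with a core $S_0$ contained in all of its sets $Q$, so that:*

(i) *conditioned on a piece, $Q\setminus S_0$ is $2p$-spread;*

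(ii) *for every $u>0$, the pieces with $2^{|S_0|}>M/u$ have total mass less than $u$;*

(iii) $\int|S_0|\,d\mu\le g\log_2(eM/g)$.

*Proof.* Suppose the elements not yet assigned have mass $x>0$. Choose a maximal set $S_0$ such that those with $S_0\subseteq Q$ have mass at least $x(2p)^{S_0}$, and make them the next piece. Maximality gives (i). The hypothesis gives $2^{|S_0|}\le M/x$. This proves (ii), and it bounds the integral in (iii) by $\int_0^g\log_2(M/x)\,dx$. □

**Lemma 4.2.** *Let $\gamma$ be a moving measure of mass $\Gamma\in[1,N^2]$, supported on subsets of $V'\subseteq V$. Let $q_j\in[N^{-5},1/8]$, $j\in V'$, be powers of $2$. One can split each set as $I=I^\flat\sqcup I^\sharp$ so that:*

(a) *$\gamma\{I:a\in I,\ S\subseteq I^\sharp\}\le q^{[S\cup a]}$ whenever $S\neq\varnothing$ and $a\notin S$;*

(b) *$\gamma\{I:I^\flat=J,\ S\subseteq I^\sharp\}\le(2q)^S\,\gamma\{I:I^\flat=J\}$ for all $J$ and $S$;*

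(c) $\sum\gamma_I|I^\flat|\le C\lambda\,(\lambda\sum1/q_j+\Gamma)$.

*If (b) is not required, the bound in (c) can be replaced by $C\lambda\sum1/q_j$.*

*Proof.* Begin with $I^\sharp=I$. As long as some pair $(a,S)$ violates (a), move $S$ from $I^\sharp$ to $I^\flat$ in every $I$ counted on the left of (a). No pair is used twice, so the process stops.

Let $(a_\nu,S_\nu)$ be the pairs used, let $U_\nu=S_\nu\cup a_\nu$, and let $g_\nu>q^{[U_\nu]}$ be the mass affected at step $\nu$. By (M1), $|S_\nu|\geq2$. Put
$$X=\sum_I\gamma_I|I^\flat|=\sum_\nu g_\nu|S_\nu|.$$
Theorem 1.4, applied in the variables $V'$ with $p=q/128$, gives a polynomial $P$ with $\operatorname{ord}_{U_\nu}P\geq|S_\nu|$ and
$$\deg P\le C\lambda\sum1/q_j+\tfrac12\sum g_\nu\le C\lambda\sum1/q_j+X/4 .$$

We claim that $\operatorname{ord}_IP\geq|I^\flat|/2$. The sets $S_\nu$ moved in $I$ are disjoint. Divide the corresponding steps into those whose $a_\nu$ lies in a set moved later in $I$, and the others. Within either class, the arrows $j\to a_\nu$ for $j\in S_\nu$ form a directed graph with outdegrees at most one and no directed cycle. This graph is a forest, so the linear forms $x_j-x_{a_\nu}$ are independent. In coordinates that include these forms, the ideals $\mathfrak p_{U_\nu}\subset\mathfrak p_I$ are generated by disjoint sets of variables. Thus $\operatorname{ord}_IP\geq\sum\operatorname{ord}_{U_\nu}P$, the sum being over either class. This proves the claim.

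Since $\gamma$ is moving, $X/2\le\deg P$. Hence $X\le C\lambda\sum1/q_j$, which is the last assertion of the lemma.

To obtain (b), note that (a) gives $\gamma\{S\subseteq I^\sharp\}\le N^{10}q^S$ when $|S|\geq2$. The same bound is clear when $|S|\le1$. For each $J$, apply Lemma 4.1 to the sets $I^\sharp$ with $I^\flat=J$, of total mass $g_J$, and move each core into $I^\flat$. This preserves (a). It gives (b), because a mixture of $2q$-spread sets is $2q$-spread.

The sum $\sum\gamma_I|I^\flat|$ grows by at most $\sum_Jg_J\log_2(eN^{10}/g_J)$. Since $\sum_JN^{-|J|}\le e$, Jensen's inequality gives
$$\sum_Jg_J\log_2(1/g_J)\le\lambda X+\Gamma\log_2(e/\Gamma).$$
This proves (c). □

### 4.2. Labels.

For the rest of the paper $N$ is larger than a suitable absolute constant. Set
$$\ell=\lceil4\lambda\rceil,\qquad r=2\lceil50\lambda^2\rceil,\qquad L=2^{11}r^6,$$
and let $K$ be the power of $2$ with $16\ell L\le K<32\ell L$. Thus $L\le C\lambda^{12}$ and $K\le C\lambda^{13}$.

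Let $\mathcal T=\{1,\frac12,\dots,2^{-\ell}\}$. A *labeling* gives each element $j$ of each set $I$ a label $t_j^I\in\mathcal T$. Write $\hat I=\{(j,t^I_j):j\in I\}$. On $V\times\mathcal T$ define $p_{(j,t)}=t/K$ for $t<1$, and $p_{(j,1)}=1$. A labeling is *admissible* for $\gamma$ if
$$\gamma\{I:U\subseteq\hat I\}\le p^{[U]}\qquad\text{for all }U\subseteq V\times\mathcal T\text{ with }|U|\geq2.\tag{2}$$

**Proposition 4.3.** *Let $\gamma$ be moving, of mass $\Gamma\in[1,N^2]$. Let $0<d_j\le2N^2$, $D=\sum d_j$, and $\tau_*\geq1/N$. After discarding sets of total mass at most $C\lambda D/\tau_*$, there is an admissible labeling with*
$$\sum_I\gamma_I\sum_{j\in I}d_jt^I_j\ \le\ CK(\lambda^3D+\lambda\tau_*\Gamma).$$

*Proof.* We work in stages $\tau=\tau_0,2\tau_0,\dots,\tau_*$, where $\tau_0=2^{-\lceil\lambda\rceil}\tau_*$. Let $t_j(\tau)$ be the least power of $2$ that is at least $K\tau/d_j$, truncated at $1$. It lies in $\mathcal T$, and $d_jt_j(\tau)\le2K\tau$. Put
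$$V_\tau=\{j:t_j(\tau)<1\},\qquad q_j=t_j(\tau)/(2K)\quad(j\in V_\tau).$$
Then $q_j\in[N^{-5},1/8]$ and $\sum1/q_j\le2D/\tau$.

Let $I_\tau$ be the part of $I$ that is unlabeled before stage $\tau$, so $I_{\tau_0}=I$. By (M2), Lemma 4.2 applies to the push-forward of $\gamma$ under $I\mapsto I_\tau\cap V_\tau$. Put $I_{2\tau}=(I_\tau\cap V_\tau)^\flat$, and give each $j\in I_\tau\setminus I_{2\tau}$ the label $t_j(\tau)$.

At the last stage use the version of Lemma 4.2 without (b), and afterwards discard the sets that are not completely labeled. Their mass is at most $C\lambda D/\tau_*$.

Stage $\tau$ contributes at most $2K\tau\sum\gamma_I|I_\tau|$ to the sum in the statement. For the first stage this is at most $2K\tau_*\Gamma$. For the others it is at most $CK\lambda(\lambda D+\tau\Gamma)$, by (c). Adding over the stages gives the stated bound.

We verify (2) before discarding, by induction on $|U|$. The left side is at most $1$ by (M1), so we may assume that all labels in $U$ are less than $1$. Each element of $U$ then belongs to at most one stage. Let $\tau$ be the earliest stage that occurs, let $S\subset V$ be the set of points of $U$ belonging to it, and let $U'$ be the rest of $U$.

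If $|U'|\le1$, then (2) follows from (a) at stage $\tau$, because labels increase with the stage.

If $|U'|\geq2$, then $\tau$ is not the last stage, and the event $U'\subseteq\hat I$ depends only on $I_{2\tau}$. By (b) and induction, the left side of (2) is at most $(2q)^Sp^{[U']}\le p^{[U]}$. □

## 5. Random sets

This section contains the two probabilistic lemmas that we need. Let $\Omega$ be a finite set. A subset of $\Omega$ is *$w$-random* if it contains each $\omega$ independently with probability $w_\omega$. Its law is denoted $\mu_w$.

### 5.1. A coupling.

The next lemma is a form of the spread lemma [ALWZ21, FKNP21], proved by the resampling method of [MNSZ22]. We need the additional containment $W\subseteq A\cup W^*$.

**Lemma 5.1.** *Let $A$ be $p$-spread, let $h\geq1$ be an integer, and suppose that $4hp\le w\le1$. Then $A$ can be coupled with two $w$-random sets $W$ and $W^*$ so that $W^*$ is independent of $A$,*
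$$W\subseteq A\cup W^*,\qquad\text{and}\qquad\mathbb E|A\setminus W|\le2^{-h}\,\mathbb E|A| .$$

*Proof.* Let $\mu$ be the law of $A$, and put $u=4p$. Take $A_0\sim\mu$ and an independent $u$-random set $X$, and put $Z=A_0\cup X$. Sample $A$ afresh from the conditional law of $A_0$ given $Z$. Then $(A,Z)$ and $(A_0,Z)$ have the same law.

Let $X^*$ be the union of $Z\setminus A$ with a fresh $u$-random subset of $A$. It is $u$-random and independent of $A$, and $X\subseteq A\cup X^*$. Moreover $A\setminus X\subseteq T:=A\cap A_0$.

The density of $Z$ with respect to $\mu_u$ is $\Phi(Z)=\sum_{B\subseteq Z}\mu(B)/u^B$. Given $Z$, the set $A$ equals $B\subseteq Z$ with probability $\mu(B)/(u^B\Phi(Z))$. Hence
$$\mathbb E\big[4^{|T|}\Phi(Z)\mid A_0\big]=\sum_B\mu(B)\,\frac{4^{|A_0\cap B|}}{u^{A_0\cap B}}\le\sum_{S\subseteq A_0}\frac{(4p)^S}{u^S}=2^{|A_0|}.$$
Relative entropy is nonnegative, so $\mathbb E\log\Phi(Z)\geq0$. Jensen's inequality now gives $\mathbb E|T|\le\frac12\mathbb E|A|$.

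We first prove the lemma with $w=1-(1-u)^h$, by induction on $h$. The case $h=1$ has just been done.

Given $X$, the set $T$ is $p$-spread, since it lies in $A_0$. Apply the case $h-1$ to this conditional law. Sample the resulting pair $(Y,Y^*)$ given $(X,T)$, independently of everything else. Then $Y$ is independent of $X$, and $Y^*$ is independent of $(A,X^*)$. So $W=X\cup Y$ and $W^*=X^*\cup Y^*$ have the required laws and independence. We have $W\subseteq A\cup W^*$ because $Y\subseteq T\cup Y^*$. We also have $A\setminus W\subseteq T\setminus Y$, which completes the induction.

For larger $w$, add the same independent random set to $W$ and to $W^*$. □

### 5.2. Smoothing.

The following is a consequence of global hypercontractivity. Its proof follows [KLLM24, KLM23], with no attempt at good constants.

**Lemma 5.2.** *Let $r\geq4$ be even, and suppose that $z\le\frac12$ and $0<w\le 2^{-10}r^{-6}z$. Let $W$ be a random set and $\mathcal G$ an event such that, for all $S\subseteq\Omega$,*
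$$\mathbb P(\mathcal G,\ S\subseteq W)\le a\,(2w)^S,\qquad\mathbb P(\mathcal G,\ W=S)\le a\,2^r\mu_w(S).$$
*Let $W'$ be an independent $\frac{z-w}{1-w}$-random set. If $f:2^\Omega\to[0,1]$ satisfies $\int f\,d\mu_z\le b$, where $b\geq2^{-r}$, then*
$$\mathbb E\,[\mathbf 1_{\mathcal G}\,f(W\cup W')]\le8ab .$$

*Proof.* Let $y_\omega$ be the indicator of $\omega$. Regard functions on $(2^\Omega,\mu_w)$ as multilinear polynomials in the variables $y_\omega-w_\omega$. Let $\partial_S$ be the derivative in the variables of $S$, and put $\sigma_\omega^2=w_\omega(1-w_\omega)$.

*Step 1.* We show that for any product measure and any $g$ homogeneous of degree $d$,
$$\|g\|_r\le(2r^{3/2})^d\max_S\|\partial_Sg\|_2 .\tag{3}$$
For real numbers $A,B$ and a uniform random sign $\varepsilon$, the binomial theorem gives
$$\mathbb E\Big(A+\frac Br(y-w)\Big)^r\le A^r+\sigma^2\sum_{i=2}^r\frac{|A|^{r-i}|B|^i}{i!}\le\mathbb E(A+\sigma\varepsilon B)^r+\sigma^2B^r .$$
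Apply this to each variable in turn. Then use Bonami's inequality [Bon70], by which $\|\cdot\|_r\le r^{d/2}\|\cdot\|_2$ for multilinear polynomials of degree at most $d$ in independent signs. We obtain
$$r^{-dr}\|g\|_r^r\le r^{dr/2}\sum_S(\sigma^2)^S\|\partial_Sg\|_2^r .$$
Since $\sum_S(\sigma^2)^S\|\partial_Sg\|_2^2=2^d\|g\|_2^2$, this proves (3).

*Step 2.* Let $F(S)=\mathbb P(\mathcal G,W=S)/\mu_w(S)$, and let $F_d$ be its homogeneous parts. By the first hypothesis, each of the $2^{|S|}$ functions obtained from $F$ by fixing the variables in $S$ has mean at most $2^{|S|}a$. So $\|\partial_SF\|_1\le4^{|S|}a$. By the second hypothesis, $\|\partial_SF\|_\infty\le2^{|S|}2^ra$. With $r'=r/(r-1)$, it follows that $\|\partial_SF\|_{r'}\le2\cdot4^{|S|}a$.

Choose $S$ with $|S|\le d$ maximizing $X=\|\partial_SF_d\|_2$. By Hölder's inequality and (3),
$$X^2=\langle\partial_SF,\partial_SF_d\rangle\le2\cdot4^da\,(2r^{3/2})^dX .$$
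Thus $X\le2a(8r^{3/2})^d$.

*Step 3.* On the event $\mathcal G$, the set $W\cup W'$ has a density $G$ with respect to $\mu_z$. It is obtained from $F$ by substituting $\frac{w_\omega}{z_\omega}(y_\omega-z_\omega)$ for $y_\omega-w_\omega$. Comparing coefficients gives
$$\|\partial_SG_d\|_{L^2(\mu_z)}\le(32r^3)^{-d}\|\partial_SF_d\|_{L^2(\mu_w)}.$$
By Step 2 and by (3) for $\mu_z$, we get $\|G_d\|_r\le2a\cdot2^{-d}$. Therefore $\|G\|_r\le4a$, and
$$\int fG\,d\mu_z\le4a\,b^{1-1/r}\le8ab.\qquad\square$$

## 6. Conclusion

We now combine §4 and §5 to prove Theorem 1.2 and Corollary 1.5. Fix a nonempty family $\mathcal I$ of subsets of $V$ with at least two elements each, and put $B=\beta(\mathbf 1_{\mathcal I})$. Then $1\le B\le N^2$. Fix an online cover attaining $B$. Truncating its weights, we may assume that they are at most $1$.

### 6.1. Encoding the ordering.

Let $\Omega=V\times(\mathcal T\setminus\{1\})$, and set
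$$z_{(i,t)}=t/2,\qquad w_{(i,t)}=t/(2L).$$
For $Z\subseteq\Omega$, let $\xi_i$ be the least $t$ with $(i,t)\in Z$, or $1$ if there is none. Order $V$ by decreasing $\xi_i$, breaking ties uniformly at random. Let $\bar k_j(Z)$ be the weight of $j$, averaged over the tie-breaking, and put
$$f_{j,t}(Z)=\bar k_j(Z)\,\mathbf 1[\xi_j=t].$$
These functions have three properties.

(O1) For every $Z$ and every $I\in\mathcal I$, we have $\sum_{j\in I}\sum_tf_{j,t}(Z)\geq1$.

(O2) The function $f_{j,t}$ depends only on $c_t(Z)$, where $c_t(i,s)=(i,\max(s,t/2))$. This is condition (i) of Definition 1.1.

(O3) We have $\sum_j\int f_{j,t}\,d\mu_z\le Bt^2$.

To see (O3), take $Z$ to be $z$-random. The ordering is then uniform. It is independent of the number $s$ of points with $\xi_i\le t$, and these points come last. Since $\mathbb P(\xi_i\le t)\le t$, we have $\mathbb E\,s(s-1)\le N(N-1)t^2$.

Define
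$$d_j=\frac1N+\max_{t\in\mathcal T}\ t^{-2}\!\int f_{j,t}\,d\mu_z,\qquad D=\sum_jd_j .$$
By (O3), $d_j\le2N^2$ and $D\le C\lambda B$.

### 6.2. Planting a labeled set.

**Proposition 6.1.** *Let $\gamma$ be a measure on $\mathcal I$ of mass $\Gamma\in[\frac12,N^2]$, with an admissible labeling. Then*
$$\Gamma\le CL\sum_I\gamma_I\sum_{j\in I}d_jt_j^I+C\lambda^4L^2D .$$

*Proof.* Draw $I$ with law $\gamma/\Gamma$, and let $A=\hat I\cap\Omega$. All the $p_\omega$ and $w_\omega$ are at least $N^{-5}$. So (2) gives $\mathbb P(S\subseteq A)\le2N^{10}p^S$ for every $S$.

Apply Lemma 4.1 to $A$. With probability at least $3/4$, the core $S_0$ has at most $11\lambda$ elements. On each piece apply Lemma 5.1, with $h=\ell$, to the $2p$-spread set $A\setminus S_0$. This is allowed because $8\ell p\le w$. Call the resulting sets $W_0$ and $W^*$, sampling them independently of $I$ given the piece and $A$. Put $W=S_0\cup W_0$. Then
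$$W\subseteq A\cup W^*,\qquad W^*\text{ is $w$-random and independent of }I.\tag{4}$$

Let $\mathcal G$ be the event that $|S_0|\le11\lambda$ and $A\subseteq W$. Since $2^{-\ell}N\le\frac14$, we have $\mathbb P(\mathcal G)\geq\frac12$. On each piece $W_0$ is $w$-random, so
$$\mathbb P(\mathcal G,\ W=S)\le N^{55\lambda}\mu_w(S)\qquad\text{for all }S.\tag{5}$$

Let $Z=W\cup W'$, where $W'$ is an independent $\frac{z-w}{1-w}$-random set. On $\mathcal G$ we have $\xi_j\le t^I_j$ for all $j\in I$. Put
$$\mathcal G_{j,s}=\mathcal G\cap\{(j,s)\in\hat I\},\qquad\gamma_{j,s}=\gamma\{I:(j,s)\in\hat I\}.$$
By (O1),
$$\frac12\le\sum_j\ \sum_{t\le s}\mathbb E\,[\mathbf 1_{\mathcal G_{j,s}}f_{j,t}(Z)].\tag{6}$$

Fix $j$ and $t\le s$ in $\mathcal T$. We apply Lemma 5.2 to $c_t(W)$, on the ground set $c_t(\Omega)$. The images of $\mu_w$ and $\mu_z$ are product measures $\mu_{\bar w}$ and $\mu_{\bar z}$. They satisfy
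$$\bar z\le\tfrac12,\qquad \bar w\le2\bar z/L=2^{-10}r^{-6}\bar z,\qquad \bar w_{(i,u)}\geq u/(2L).$$
We claim that for every $S'\subseteq c_t(\Omega)$,
$$\mathbb P\big((j,s)\in\hat I,\ S'\subseteq c_t(A)\big)\le a\,\bar w^{S'},\qquad a:=\frac1\Gamma\Big(\frac{2L\gamma_{j,s}}s+\frac{16\ell^2L^2}{t^2}\Big).\tag{7}$$

If $S'\subseteq\{(j,s)\}$, the first term of $a$ suffices. Otherwise, unless the probability is zero, $S'\setminus\{(j,s)\}$ consists of pairs $(i_1,s_1),\dots,(i_b,s_b)$, where $b\geq1$ and $j,i_1,\dots,i_b$ are distinct.

Put $v_0=p_{(j,s)}$ and $v_\nu=s_\nu/(2L)$ for $\nu\geq1$, and increase $v_0$ to $s/(2L)$ if $s<1$. Every $v_\nu$ lies in $[t/(4L),1]$, and $\prod_{\nu\geq0}v_\nu\le\bar w^{S'}$. The label of $i_\nu$ has at most $\ell$ possible values, and for each of them the corresponding $p$ is at most $v_\nu/\ell$. Summing (2) over these choices bounds $\Gamma$ times the probability in (7) by
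$$\ell^2\,(4L/t)^2\prod_{\nu\geq0}v_\nu .$$
This proves (7).

By (4) and (7), for every $S\subseteq c_t(\Omega)$,
$$\mathbb P(\mathcal G_{j,s},\ S\subseteq c_t(W))\le\sum_{S'\subseteq S}a\,\bar w^{S'}\bar w^{S\setminus S'}=a\,(2\bar w)^S .$$
The second hypothesis of Lemma 5.2 follows from (5), since $a\geq N^{-2}$ and $r\geq100\lambda^2$. We also have $d_jt^2\geq2^{-r}$. In view of (O2), the lemma bounds the corresponding term of (6) by $8a\,d_jt^2$.

Substitute this in (6) and multiply by $\Gamma$. Since $\sum_{t\le s}t^2\le2s^2$ and $|\mathcal T|=\ell+1$, the proposition follows. □

### 6.3. Proof of Theorem 1.2.

The lower bound is Proposition 2.2. For the upper bound we may assume that $m\geq0$ and $\max_Im_I=1$. Then $\beta(m)\geq1$ and $\alpha(m)\le N^2$, so bounded values of $N$ are absorbed in the constant.

First let $m=\mathbf 1_{\mathcal I}$. By (M2) and (M3), there is a moving measure on $\mathcal I$ of mass $\Gamma=\alpha(m)\in[1,N^2]$. Apply Proposition 4.3 with the $d_j$ of §6.1 and with $\tau_*=\eta/(LK\lambda)$, where $\eta>0$ is a small absolute constant.

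If the discarded mass is at least $\Gamma/2$, then $\Gamma\le C\lambda D/\tau_*\le C\lambda^{27}D/\eta$. Otherwise Proposition 6.1 applies to what remains, and gives
$$\Gamma/2\le CLK\lambda^3D+C\eta\Gamma+C\lambda^4L^2D .$$
Fix $\eta$ so that $C\eta\le1/4$. In both cases $\Gamma\le C\lambda^{28}D$, and therefore
$$\alpha(\mathbf 1_{\mathcal I})\le C\lambda^{29}\beta(\mathbf 1_{\mathcal I}).$$

For general $m$, let $\mathcal I_s=\{I:m_I\geq2^{-s}\}$ for $1\le s\le\lceil2\lambda\rceil$. Then
$$m\le N^{-2}\mathbf 1+\sum_s2^{1-s}\mathbf 1_{\mathcal I_s},\qquad\beta(\mathbf 1_{\mathcal I_s})\le2^s\beta(m).$$
Since $\alpha$ is monotone and sublinear, $\alpha(m)\le1+C\lambda^{30}\beta(m)\le C\lambda^{30}\beta(m)$. □

### 6.4. Proof of Corollary 1.5.

Put $\rho=\Delta^{-1/(b-1)}$. The family has $N\Delta/b$ members. Apply Theorem 1.4 with all $p_j$ equal to a power of $2$ in $[\rho/16,\rho/8]$. We obtain a polynomial of degree at most $48N/\rho$ and of order at least $b-1$ along each member. This is the upper bound.

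For the lower bound, give each member mass $\rho^{b-2}$. The members containing a nonempty set $U$ then have mass at most $\rho^{|U|-2}$, and the total mass is $\Gamma=N/(b\rho)$. Counting pairs shows that $1/\rho\le N$, so $\Gamma\in[1,N^2]$ and we may again assume that $N$ is large.

Label every element by the least power of $2$ that is at least $K\rho$, truncated at $1$. This labeling is admissible, and $\sum_I\gamma_I\sum_{j\in I}d_jt_j^I\le2KD$. Propositions 6.1 and 2.2 give
$$\Gamma\le C\lambda^{29}\beta(\mathbf 1_{\mathcal I})\le C\lambda^{29}\alpha(\mathbf 1_{\mathcal I}).\qquad\square$$
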